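\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,mathrsfs,fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Po}{{\rm Po}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fin}{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}
{\Large\bf The Chen-Stein method for percolation clusters,\\[1mm] and the specific heat in every dimension}
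\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent{\bf Abstract}: We prove a moment inequality, valid on every finite weighted graph, for the amount of contact between distinct percolation clusters. This is the quantity that governs the Malliavin-Chen-Stein approximation of the number of clusters. We use the inequality: (i) to show that the free energy of bond percolation on $\ZZ^d$ is twice differentiable across the critical point, with a H\"older continuous second derivative, in every dimension; (ii) to improve by a power the two-arm estimate of Aizenman, Kesten and Newman, as well as the Moore-Shannon bound on the slope of connection probabilities; and (iii) to approximate the number of clusters in a box with $n$ vertices by a translated Poisson law, with a total variation error of order $n^{-1/2}$, critical point included. No information about the critical behaviour of the model is used.}

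\section{Introduction and motivation}

In this paper we study the number of clusters of Bernoulli bond percolation by means of the Malliavin calculus on the Poisson space. Our starting point is an inequality of Peccati \cite[Theorem 3.1]{Pec}, obtained by inserting the Malliavin integration by parts formula into the Chen-Stein equation. It bounds the distance between an integer-valued functional $F$ and a Poisson law by two terms. The first measures the fluctuations of $\langle DF,-DL^{-1}F\rangle$, and the second contains the factor $DF(DF-1)$, where $DF$ is the effect on $F$ of one additional point.

Opening an edge lowers the number of clusters by zero or one. Hence, if $F$ is the number of vertices minus the number of clusters, the second term vanishes identically. The iterated difference $D^2F$ also takes only two values. As a result, a single geometric quantity, the {\it contact} between two clusters, controls both the surviving Chen-Stein term and the second derivative of the expected number of clusters. Our main estimate (Theorem \ref{t:contact}) states that contacts have a moment of order strictly larger than two, uniformly over all finite graphs. It settles a classical regularity question in percolation theory, which we now describe.

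\subsection{Motivation: the free energy of percolation}

Fix $d\geq 2$, and let $\PP_p$ be the law of bond percolation on $\ZZ^d$ with parameter $p$. Write $\cC_0$ for the cluster of the origin. The {\it free energy}, or number of clusters per vertex, is
\[
\kappa(p):=\EE_p\big[\,|\cC_0|^{-1}\big].
\]
Its study goes back to Sykes and Essam \cite{SE}, and $\kappa''$ plays the role of the specific heat. A long-standing prediction is that $\kappa$ is twice, but not three times, differentiable at the critical point $p_c$. More precisely, one expects that $\kappa'''(p)\approx|p-p_c|^{-1-\alpha}$ with a {\it negative} exponent $\alpha$; see \cite[Chapters 4 and 9]{Gri}. The classical results in this direction are the following.

\begin{thm}[See \cite{AKN,Kes,YZ}]\label{t:known}
The function $\kappa$ is continuously differentiable in every dimension. It is twice continuously differentiable when $d=2$. Its left derivative of any given order at $p_c$ is finite when $d$ is sufficiently large.
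\end{thm}

The last two assertions rest on quantitative information about nearly critical clusters, supplied respectively by planarity and by the lace expansion. To the best of our knowledge, even the boundedness of $\kappa''$ near $p_c$ has remained open in the intermediate dimensions, and in particular for $d=3$. We prove the following statement, where $\Lambda_\ell:=\{1,\dots,\ell\}^d$, $\ell\geq2$, and $\Po(\lambda)$ is a Poisson random variable with mean $\lambda$.

\begin{thm}\label{t:lattice}
There exist absolute constants $\eps>0$ and $C<\infty$ such that the following properties hold for every $d\geq2$ and $p\in(0,1)$.
\begin{itemize}
\item[\rm (i)] The function $\kappa$ is twice continuously differentiable on $(0,1)$, and $\kappa''$ is H\"older continuous with exponent $\eps$ on every compact subinterval.

\item[\rm (ii)] For every edge $e$ and every $n\geq1$,
\[
\PP_p\big(\mbox{the ends of $e$ lie in distinct clusters, each of size at least $n$}\big)\leq \frac{C}{p^{2}\,n^{1/2+\eps}}.
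\]

\item[\rm (iii)] For every two sets $A,B\subset\Lambda_\ell$,
\[
\frac{d}{dp}\PP_p\big(\mbox{$A$ is connected to $B$ in $\Lambda_\ell$}\big)\leq \frac{C\,|\Lambda_\ell|^{1/2-\eps}}{p(1-p)}.
\]

\item[\rm (iv)] Let $K$ be the number of clusters of the percolation restricted to $\Lambda_\ell$. There exist $b\in\ZZ$ and $\lambda>0$ such that
\[
d_{TV}\big(K,\,b-\Po(\lambda)\big)\leq C_{d,p}\,|\Lambda_\ell|^{-1/2},
\]
where $C_{d,p}$ is independent of $\ell$ and locally bounded in $p$. The same bound holds for the Kolmogorov distance between $(K-\EE K)/\sqrt{\Var K}$ and a standard Gaussian random variable, and for this distance the order $|\Lambda_\ell|^{-1/2}$ is optimal.
\end{itemize}
\end{thm}

\begin{rem}{\rm
\begin{enumerate}
\item By Point (i), if the exponent $\alpha$ exists then $\alpha\leq-\eps$. This is the strict inequality appearing in the Harris criterion \cite{Har}. Our value of $\eps$ is extremely small, and we do not address the other half of the prediction, namely the singularity of $\kappa'''$.

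\item With $\eps=0$, Point (ii) is the two-arm estimate of Aizenman, Kesten and Newman \cite{AKN}, in the form given to it by Hutchcroft \cite{Hut1}. Hutchcroft \cite{Hut2} improved the exponent $1/2$ under the assumption of a power-law bound on the cluster size. Cerf \cite{Cerf} obtained an exponent larger than $1/2$, depending on $d$, for the more restrictive event where the two clusters reach {\it distance} $n$.

\item With $\eps=0$, and with the volume measured by the number of edges, Point (iii) holds for arbitrary events. That estimate is due to Moore and Shannon \cite{MS}, and it underlies the bound $\nu\geq2/d$ of \cite{CCFS} for finite-size correlation length exponents. Point (iii) makes the latter bound strict for the exponent defined by the width of the crossing window.

\item Central limit theorems for $K$ are proved in \cite{CG} and, for all $p$, in \cite{Pen,Zha}. Local limit theorems for cluster counts appear in \cite{PP}. For related connectivity functionals, rates have been derived from two-arm estimates in \cite{CS,LPY}; they are slower than the inverse square root of the volume.
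\end{enumerate}}
\end{rem}

We proceed as follows. Section \ref{s:frame} represents percolation on a Poisson space. Section \ref{s:main} presents our general inequalities and contains the Chen-Stein argument. Section \ref{s:contact} proves the contact inequality, and Section \ref{s:lattice} deduces Theorem \ref{t:lattice}. The formulae of Malliavin calculus that we use are stated in the Appendix.

\section{Framework}\label{s:frame}

A {\it network} is a triple $G=(V,E,w)$, where $(V,E)$ is a finite graph without loops (multiple edges are allowed) and $w_e\in(0,\infty)$ for $e\in E$. We write $w(E')=\sum_{e\in E'}w_e$ and $W:=w(E)$. The letter $C$ denotes absolute constants, whose value may change from line to line.

Let $\eta$ be a Poisson measure on $E\times(0,\infty)$ with control $w\otimes dt$, identified with its set of points. The second coordinate of a point is its {\it time}. We denote by $\eta_t$ the set of points with time at most $t$, and by $\sF_t$ the $\sigma$-field that it generates. A {\it configuration} is a finite subset of $E\times(0,\infty)$. An edge is {\it open} in a configuration if it carries at least one point, and the {\it clusters} are the vertex sets of the connected components of the open subgraph.

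In $\eta_t$, the edges are open independently, with probabilities $1-e^{-tw_e}$. In particular, $\eta_1$ realizes bond percolation with arbitrary edge probabilities in $(0,1)$. Let $k(t)$ be the expected number of clusters of $\eta_t$, and let $\sP_t$ be the set of unordered pairs of distinct clusters of $\eta_t$.

\begin{defi}[Contacts]{\rm
The {\it contact} $\tau(A,B)$ between disjoint sets $A,B\subset V$ is the total weight of the edges with one end in $A$ and the other in $B$. When only the edges of $E'\subset E$ are counted, we write $\tau^{E'}(A,B)$. For $r\geq1$ we set
\[
S_r(G):=\EE\sum_{\{A,B\}\in\sP_1}\tau(A,B)^r .
\]}
\end{defi}

\subsection{Add-one costs}

If $H$ is a function of the numbers of points carried by the edges, we denote by $D_eH$ the increment of $H$ caused by one more point on $e$. When $H$ depends only on the set of open edges, the forward equation of this finite Markov chain reads
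\begin{equation}\label{e:russo}
\frac{d}{dt}\EE H(\eta_t)=\sum_{e\in E}w_e\,\EE\, D_eH(\eta_t).
\end{equation}

If the ends of $e$ lie in distinct clusters $A$ and $B$, put $\xi_e=1$ and $\tau_e=\tau(A,B)$. Otherwise put $\xi_e=\tau_e=0$. Define
\[
F:=|V|-\#\{\mbox{clusters}\},\qquad Y:=\sum_{e\in E}w_e\xi_e .
\]
Then
\begin{equation}\label{e:costs}
D_eF=\xi_e\in\{0,1\},\qquad D_eY=-\tau_e ,
\end{equation}
and (\ref{e:russo}) gives
\begin{equation}\label{e:kder}
k'(t)=-\EE Y(\eta_t),\qquad k''(t)=\EE\sum_{\{A,B\}\in\sP_t}\tau(A,B)^2 .
\end{equation}
In particular $k$ is convex, so that
\begin{equation}\label{e:Ymean}
\EE Y(\eta_t)\leq \frac{k(0)-k(t)}{t}\leq\frac{|V|}{t}.
\end{equation}
Note also that $S_1(G)\leq W$, and that $S_r(G)=\EE\sum_e w_e\tau_e(\eta_1)^{r-1}$ for $r>1$.

\subsection{Restriction to a random set of edges}

For $1\leq r\leq 3$, let $c_r(n)$ be the least constant such that $S_r(G)\leq c_r(n)W$ for all networks with at most $n$ vertices. This constant is finite. Indeed, there are at most $3^n$ pairs of disjoint sets, two such sets $A,B$ are both clusters with probability at most $e^{-\tau(A,B)}$, and $\tau^re^{-\tau}\leq C\tau\leq CW$.

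The class of networks is stable under conditioning, and this yields the following estimate.

\begin{lemma}\label{l:restrict}
Let $0<s\leq1$, and let $E'\subset E$ be a random set determined by $\eta_{1-s}$ and by random variables independent of $\eta$. Then
\[
\EE\sum_{\{A,B\}\in\sP_1}\tau^{E'}(A,B)^r\leq c_r(|V|)\,s^{1-r}\,\EE\, w(E').
\]
\end{lemma}

\noindent{\it Proof.} Condition on the independent variables, on $\eta_{1-s}$, and on the points of $\eta$ in $(E\setminus E')\times(1-s,1]$. Contract all edges known to be open, keep only the edges of $E'$ that have not become loops, and give them the weights $sw_e$. The resulting network has at most $|V|$ vertices and total weight at most $sw(E')$. The remaining points of $\eta_1$ define percolation at time $1$ on this network. Its clusters correspond to those of $\eta_1$, and its contacts are the numbers $s\tau^{E'}(A,B)$. Apply the definition of $c_r(|V|)$ and take expectations.\fin

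\section{General inequalities on finite networks}\label{s:main}

In this section $E\neq\varnothing$, and all functionals are evaluated at $\eta_1$. We set
\[
\sigma^2:=\Var F>0,\qquad a:=\lfloor \EE F-\sigma^2\rfloor,\qquad \lambda:=\EE F-a\in[\sigma^2,\sigma^2+1).
\]
Our first statement adapts \cite[Theorem 3.1]{Pec}. The translation by $a$, which nearly matches the variances, is a device taken from \cite{BC,Rol}.

\begin{thm}[Chen-Stein bound for the number of clusters]\label{t:stein}
For every network,
\[
d_{TV}\big(F,\,a+\Po(\lambda)\big)\leq\frac{2+2\sqrt{\Var Y}}{\sigma^2}.
\]
\end{thm}

By (\ref{e:costs}), the fluctuations of $Y$ are driven by the contacts. The next result is the central estimate of the paper.

\begin{thm}[Contact inequality]\label{t:contact}
There exist absolute constants $q\in(2,5/2]$ and $C<\infty$ such that, for every network,
\[
S_q(G)\leq C\min\{W,|V|\}.
\]
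\end{thm}

The two results combine into a bound that holds for arbitrary graphs and edge probabilities.

\begin{thm}[Universal Poisson approximation]\label{t:tv}
For every network, $\Var Y\leq C|V|$. Consequently,
\[
d_{TV}\big(F,\,a+\Po(\lambda)\big)\leq \frac{C\sqrt{|V|}}{\sigma^2}.
\]
\end{thm}

\begin{rem}{\rm
The Poincar\'e inequality only gives $\Var Y\leq S_3(G)$. One should not expect $S_3(G)$ to be of order $|V|$: for critical planar percolation, the predicted four-arm exponent $5/4$ suggests that Theorem \ref{t:contact} fails for $q\geq8/3$. The proof below shows that any $q>2$ is enough.}
\end{rem}

\noindent{\it Proof of Theorem \ref{t:stein}.} By (\ref{e:costs}) and Mehler's formula (\ref{e:mehler}),
\[
\Gamma:=\langle DF,-DL^{-1}F\rangle=\sum_{e}w_e\,\xi_e\,\bar\xi_e,\qquad\mbox{where}\quad \bar\xi_e:=\int_0^1P_s\xi_e\,ds .
\]
By (\ref{e:ibp}), $\EE\Gamma=\sigma^2$. Put $X=F-a$, so that $\EE X=\lambda$. Given $A\subset\ZZ_+$, define $f:\ZZ\to\mathbb R$ by $f(j)=0$ for $j\leq0$ and
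\[
\lambda f(j+1)-jf(j)={\bf 1}_A(j)-\PP(\Po(\lambda)\in A),\qquad j\geq0 .
\]
The increments $\Delta f(j)=f(j+1)-f(j)$ satisfy $|\Delta f(j)|\leq1/\lambda$. This is \cite[Lemma 1.1.1]{BHJ} for $j\geq1$, and it follows from the definition for $j\leq0$.

Since $D_eX\in\{0,1\}$, the chain rule $D_ef(X)=\Delta f(X)D_eF$ is exact. Hence (\ref{e:ibp}) gives $\EE[(X-\lambda)f(X)]=\EE[\Delta f(X)\Gamma]$, and
\[
\PP(X\in A)-\PP(\Po(\lambda)\in A)\,\PP(X\geq0)=\EE[\lambda f(X+1)-Xf(X)]=\EE[\Delta f(X)(\lambda-\Gamma)].
\]
By Chebyshev's inequality, $\PP(X<0)\leq\sigma^2/\lambda^2\leq\sigma^{-2}$. The total variation distance is the supremum of $\PP(\Po(\lambda)\in A)-\PP(X\in A)$ over $A\subset\ZZ_+$, whence
\[
d_{TV}(X,\Po(\lambda))\leq\frac{2+\sqrt{\Var\,\Gamma}}{\sigma^2}.
\]

It remains to compare $\Gamma$ with $Y$, by a domination argument in the spirit of Newman \cite{New}. The functionals $\xi_e$ and $\bar\xi_e$ are nonincreasing and take values in $[0,1]$. Therefore, with $\bar Y:=\int_0^1P_sY\,ds$,
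\[
0\leq-D_{e}\Gamma\leq-D_{e}(Y+\bar Y),\qquad e\in E .
\]
Formula (\ref{e:clark}) then yields $\Var\,\Gamma\leq\Var(Y+\bar Y)$. This is at most $4\Var Y$, because each $P_s$ is a contraction of $L^2$ preserving the mean.\fin

\noindent{\it Proof of Theorem \ref{t:tv}, assuming Theorem \ref{t:contact}.} Write $S=S_q(G)$. By (\ref{e:costs}) and (\ref{e:clark}),
\begin{equation}\label{e:varY}
\Var Y=\int_0^1\EE\sum_e w_e\,u_e(s)^2\,ds,\qquad u_e(s):=\EE[\tau_e\,|\,\sF_{1-s}].
\end{equation}
Fix $s\in(0,1)$. For $y>0$, let $E_y=\{e:u_e(s)>y\}$ and $\rho(y)=\EE\,w(E_y)$. The inequalities of Markov and Jensen give
\begin{equation}\label{e:level1}
\rho(y)\leq S\,y^{1-q}.
\end{equation}
Let $r=q/(q-1)\in(1,2)$. Since $\tau^r\leq\tau+\tau^q$, Theorem \ref{t:contact} shows that $c_r(n)\leq C$ for all $n$. The set $E_y$ is $\sF_{1-s}$-measurable, so that H\"older's inequality and Lemma \ref{l:restrict} yield
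\[
y\rho(y)\leq\EE\sum_{e\in E_y}w_e\tau_e=\EE\sum_{\{A,B\}\in\sP_1}\tau(A,B)\,\tau^{E_y}(A,B)\leq CS^{1/q}\big(s^{1-r}\rho(y)\big)^{1/r}.
\]
Rearranging, we get
\begin{equation}\label{e:level2}
\rho(y)\leq CS\,s^{-1}y^{-q}.
\end{equation}
We use (\ref{e:level1}) for $y\leq1/s$ and (\ref{e:level2}) for $y>1/s$. Since $2<q<3$,
\[
\EE\sum_e w_eu_e(s)^2=\int_0^\infty2y\rho(y)\,dy\leq CS\,s^{q-3}.
\]
The right-hand side is integrable on $(0,1)$. Hence (\ref{e:varY}) gives $\Var Y\leq CS\leq C|V|$, and Theorem \ref{t:stein} concludes the proof.\fin

\section{Proof of the contact inequality}\label{s:contact}

The plan is to cover the contacts between large clusters by sets of edges that are known at a time $1-s$ and whose weight is much smaller than $sW$. Lemma \ref{l:restrict} will then bound $c_q(n)$ by half of itself plus a constant.

Isolated vertices of $G$ play no role, and we assume that there are none. Unless otherwise stated, clusters are those of $\eta_t$ for a time $t\in I:=[1/2,2]$.

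\subsection{Digression: explorations and ghosts}\label{ss:ghost}

The two tools of this subsection, namely the fluctuation of a cluster and the ghost field, come from \cite{AKN} and \cite{GGR}. We treat them by martingale estimates, as Hutchcroft does in \cite{Hut1}.

Let $m_x$ be the total weight of the edges at the vertex $x$, and let $m(A)=\sum_{x\in A}m_x$, so that $m(V)=2W$. We use the following notation:
\begin{itemize}
\item[--] $\cC_x$ is the cluster of $x$, and $v_x:=m(\cC_x)$;
\item[--] $T_x$ is the total weight of the edges having at least one end in $\cC_x$, so that $T_x\leq v_x$;
\item[--] $N_x$ is the number of points of $\eta_t$ on these edges, and $Z_x:=N_x-tT_x$.
\end{itemize}

Reveal the edges meeting $\cC_x$ one at a time, starting with the edges at $x$ and always choosing an edge that meets the part of the cluster already found. Lay the segments $\{e\}\times(0,t]$ end to end, after rescaling them to length $tw_e$. When the exploration stops, continue with an independent Poisson process. The choice of each segment depends only on the previous ones, so we obtain a unit rate Poisson process $(\Pi_u)_{u\geq0}$ with $N_x=\Pi_{tT_x}$. On the event $\{T_x\leq r\}$ one has $|Z_x|\leq\sup_{u\leq2r}|\Pi_u-u|$. Doob's inequality therefore gives
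\begin{equation}\label{e:doob}
\EE[Z_x^2;\,T_x\leq r]\leq Cr\quad(r>0),\qquad \EE[Z_x^6;\,T_x\leq r]\leq Cr^3\quad(r\geq1).
\end{equation}

If $T(A)$ is the weight of the edges meeting $A$, then
\begin{equation}\label{e:law}
\PP(\cC_x=A,\,N_x=n)=c(x,A,n)\,t^ne^{-tT(A)},
\end{equation}
where $c(x,A,n)$ does not depend on $t$. Differentiating, we get, for every real function $\varphi$ on the subsets of $V$,
\begin{eqnarray}
t\,\frac{d}{dt}\EE\varphi(\cC_x)&=&\EE[\varphi(\cC_x)Z_x],\label{e:d1}\\
t^3\frac{d^3}{dt^3}\EE\varphi(\cC_x)&=&\EE[\varphi(\cC_x)Q_x],\qquad Q_x:=Z_x^3-3N_xZ_x+2N_x.\label{e:d3}
\end{eqnarray}

Let $(\gamma_x)_{x\in V}$ be independent exponential variables with rates $m_x$, independent of $\eta$.

\begin{defi}[Marks and blocks]{\rm
Fix $h>0$ and a configuration. A cluster is {\it marked} if it contains a vertex $x$ with $\gamma_x\leq h$. We write $\cG_h$ for the union of the marked clusters. The {\it blocks} are the unmarked clusters, together with $\cG_h$ if it is not empty. An edge is {\it spanned} by the configuration if its two ends lie in the same block.}
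\end{defi}

Given $\eta$, a cluster $A$ is unmarked with probability $e^{-hm(A)}$. Being spanned is an increasing property of the configuration. Let $\sP_t^h$ be the set of unordered pairs of distinct blocks of $\eta_t$, and let $\cE_h(t)$ be the set of edges joining two distinct marked clusters of $\eta_t$.

We decompose $k=a_h+b_h$, where $a_h(t)$ and $b_h(t)$ are the expected numbers of unmarked and of marked clusters. Both counts have add-one costs in $\{0,-1\}$. The first drops when the new edge joins two blocks, and the second when it belongs to $\cE_h(t)$. Thus (\ref{e:russo}) gives, exactly as in (\ref{e:kder}),
\begin{equation}\label{e:ader}
a_h'(t)=-\EE\sum_{\{A,B\}\in\sP^h_t}\tau(A,B),\qquad a_h''(t)=\EE\sum_{\{A,B\}\in\sP^h_t}\tau(A,B)^2,
\end{equation}
and
\begin{equation}\label{e:pi}
\pi_h(t):=\EE\,w(\cE_h(t))=-b_h'(t).
\end{equation}
These identities hold for all $t>0$.

\begin{lemma}[Third order estimates]\label{l:third}
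For $0<h\leq1$ and $t\in I$,
\[
|a_h'''(t)|\leq \frac{CW}{\sqrt h},\qquad\qquad \EE\sum_{\{A,B\}\in\sP_t^h}\tau(A,B)^3\leq\frac{CW}{\sqrt h}.
\]
\end{lemma}

\noindent{\it Proof.} {\it Step 1: The third derivative.} Since $a_h(t)=\sum_xm_x\EE[e^{-hv_x}/v_x]$, by (\ref{e:d3}) it suffices to prove that
\[
\EE\big[|Q_x|\,e^{-hv_x}/v_x\big]\leq Ch^{-1/2}.
\]
For $r\geq1$, the inequality $N_x\leq|Z_x|+2v_x$ and (\ref{e:doob}) give $\EE[|Q_x|;v_x\leq r]\leq Cr^{3/2}$. Summing over the events $\{2^j<v_x\leq2^{j+1}\}$, we see that $\{v_x>1\}$ contributes at most $C\sum_{j\geq0}2^{j/2}e^{-h2^j}\leq Ch^{-1/2}$.

On $\{v_x\leq1\}$ we have $m_x\leq v_x\leq1$, $N_x\leq\Pi_2$ and $|Q_x|\leq C(N_x^3+v_x)$. Moreover, $N_x=0$ unless an edge at $x$ is open, that is, unless $\Pi_{tm_x}\geq1$. The contribution of this event is therefore at most
\[
C+Cm_x^{-1}\,\EE[\Pi_2^3\,\Pi_{tm_x}]=C+Ct\,\EE[(\Pi_2+1)^3]\leq C.
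\]

\noindent{\it Step 2: One cluster against the marked set.} We claim that, for every $g>0$,
\begin{equation}\label{e:one}
\EE[\tau(\cC_x,\cG_g)^3;\,x\notin\cG_g]\leq Cg^{-3/2}.
\end{equation}
If $g\geq1$, the left-hand side is at most $\EE[v_x^3e^{-gv_x}]\leq Cg^{-3}$.

Assume that $g<1$. The event $\{\cG_g=U\}$ depends only on $\gamma$ and on the edges meeting $U$. Conditionally on this event, for $U\not\ni x$, the set $\cC_x$ is therefore the cluster of $x$ for ordinary percolation on the network induced by $V\setminus U$. Let $T_x',N_x',Z_x'$ be the corresponding variables for that network; they satisfy (\ref{e:doob}) conditionally. The edges between $\cC_x$ and $U$ are closed, so that $N_x'=N_x$ and $T_x'=T_x-\tau(\cC_x,U)$. Hence
\[
t\,\tau(\cC_x,\cG_g)=Z_x'-Z_x\qquad\mbox{on }\{x\notin\cG_g\}.
\]
The event $B_j=\{x\notin\cG_g,\ j\leq gv_x<j+1\}$ has probability at most $e^{-j}$, and on it $T_x'\leq T_x\leq(j+1)/g$. By Cauchy-Schwarz and (\ref{e:doob}),
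\[
\EE[\tau(\cC_x,\cG_g)^3;B_j]\leq Ce^{-j/2}\big((j+1)/g\big)^{3/2}.
\]
Summing over $j\geq0$ proves (\ref{e:one}).

\smallskip
\noindent{\it Step 3: Summing over blocks.} For a cluster $A$, let $\gamma(A)=\min_{x\in A}\gamma_x$, and let $U_A$ be the union of the clusters $B$ with $\gamma(B)<\gamma(A)$. If $A$ is unmarked at level $h$, then $U_A$ consists of $\cG_h$ and of the unmarked clusters preceding $A$. By the superadditivity of $u\mapsto u^3$,
\[
\sum_{\{A,B\}\in\sP_t^h}\tau(A,B)^3\leq\sum_{A:\,\gamma(A)>h}\tau(A,U_A)^3 .
\]
Given $\eta$, the variables $\gamma(A)$ are independent and exponential with rates $m(A)$. Conditioning on $\gamma(A)=g$, we find that the right-hand side has expectation
\[
\int_h^\infty\sum_xm_x\,\EE[\tau(\cC_x,\cG_g)^3;\,x\notin\cG_g]\,dg .
\]
By (\ref{e:one}), this is at most $CWh^{-1/2}$.\fin

\subsection{Two sparse sets of edges}

For $1/2\leq t<t'\leq1$, let $\cD_h(t,t')$ be the set of edges that are spanned by $\eta_{t'}$, but neither by $\eta_t$ nor by any configuration $\eta_t\cup\{z\}$ with $z\in\eta_{t'}\setminus\eta_t$. These are the edges that need at least two of the new points in order to be spanned.

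\begin{lemma}\label{l:two}
For $0<h\leq1$, one has $\ \EE\,w(\cD_h(t,t'))\leq C(t'-t)^2h^{-1/2}W$.
\end{lemma}

\noindent{\it Proof.} Put $s=t'-t$. By (\ref{e:ader}) and Lemma \ref{l:third}, the edges spanned by $\eta_{t'}$ and not by $\eta_t$ have expected weight
\[
a_h'(t')-a_h'(t)\leq s\,a_h''(t)+Cs^2h^{-1/2}W .
\]
Given $\eta_t$ and $\gamma$, the number of new points between two blocks $A,B$ is Poisson with mean $s\tau(A,B)$. If it is positive, a single new point spans all the edges between $A$ and $B$. The edges spanned in this way have expected weight
\[
\EE\sum_{\{A,B\}\in\sP_t^h}\tau(A,B)\big(1-e^{-s\tau(A,B)}\big)\geq s\,a_h''(t)-\frac{s^2}{2}\,\EE\sum_{\{A,B\}\in\sP_t^h}\tau(A,B)^3 .
\]
When we subtract the two estimates, the terms $s\,a_h''(t)$ cancel, and Lemma \ref{l:third} bounds what remains.\fin

The argument of \cite{AKN} gives $\pi_h\leq C\sqrt h\,W$ for all $h$. We need a small constant in place of $C$, but only for one value of $h$, which may depend on the network.

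\begin{lemma}[A good scale]\label{l:scale}
For every $\zeta>0$ there exists $h_0=h_0(\zeta)>0$ with the following property. Every network admits $h\in[h_0,1]$ such that
\[
\pi_h(1-s)\leq\zeta\sqrt h\,W\qquad\mbox{for all }0\leq s\leq\sqrt h/2 .
\]
\end{lemma}

\noindent{\it Proof.} Let $h\leq1$, $0\leq s\leq\sqrt h/2$ and $t=1-s$. We write $\PP^t$ and $\EE^t$ to indicate the time at which clusters are taken. Since $b_h(t)=\sum_xm_x\EE^t[(1-e^{-hv_x})/v_x]$, relations (\ref{e:d1}) and (\ref{e:pi}) yield
\[
\pi_h(t)\leq2\sum_xm_x\,\EE^t\big[|Z_x|\min\{h,1/v_x\}\big].
\]
Fix $R\geq2$ and let $B_{x,h}=\{1/R<hv_x\leq R\}$. We split the last expectation into three parts, and apply (\ref{e:doob}) to each of them:
\begin{itemize}
\item[--] the event $\{hv_x\leq1/R\}$ contributes at most $Ch(Rh)^{-1/2}=C\sqrt{h/R}$;
\item[--] the event $\{hv_x>R\}$ contributes at most $C\sum_{j\geq0}(2^jR/h)^{-1/2}\leq C\sqrt{h/R}$;
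\item[--] the event $B_{x,h}$ contributes at most $C\sqrt{hR\,\PP^t(B_{x,h})}$, by Cauchy-Schwarz.
\end{itemize}

By (\ref{e:law}), the density of the law of $(\cC_x,N_x)$ at time $1$ with respect to its law at time $t$ is
\[
t^{-N_x}e^{-sT_x}\geq e^{s(N_x-T_x)}=\exp(sZ_x-s^2T_x),\qquad Z_x=N_x-tT_x.
\]
On $B_{x,h}\cap\{|Z_x|\leq R^2/\sqrt h\}$, this density is at least $e^{-2R^2}$. The rest of $B_{x,h}$ has $\PP^t$-probability at most $CR^{-3}$, by (\ref{e:doob}). Thus
\[
\PP^t(B_{x,h})\leq CR^{-3}+e^{2R^2}\,\PP^1(B_{x,h}).
\]
Setting $\beta(h)=(2W)^{-1}\sum_xm_x\PP^1(B_{x,h})$ and using Jensen's inequality, we conclude that
\[
\pi_h(t)\leq C\sqrt h\,W\Big(R^{-1/2}+e^{R^2}\sqrt{R\,\beta(h)}\Big).
\]
For each $x$, the events $B_{x,h}$ with $h=R^{-2j}$, $0\leq j<J$, are disjoint. Hence $\beta(h)\leq1/J$ for one of these values of $h$. Choose first $R$ and then $J$ large enough in terms of $\zeta$, and take $h_0=R^{-2J}$.\fin

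\subsection{The renormalization argument}

\noindent{\it Proof of Theorem \ref{t:contact}.} Let $\theta\in(0,1/26]$ and $q\in(2,5/2]$ be parameters, to be fixed in Step 3. Until then, no constant depends on them. Let $G$ have at most $n$ vertices, and let $h\in[h_0,1]$ be given by Lemma \ref{l:scale} with $\zeta=\theta^2$. Marks and blocks refer to this value of $h$. Put $s_j=2^{-j}\theta\sqrt h$ for $j\geq0$, and define
\[
E_0:=\cE_h(1-s_0),\qquad E_j:=\cD_h(1-13s_j,\,1-s_j)\quad(j\geq1).
\]
The set $E_j$ is determined by $\eta_{1-s_j}$ and $\gamma$. By Lemmas \ref{l:two} and \ref{l:scale},
\begin{equation}\label{e:sparse}
\EE\,w(E_j)\leq C\theta\,2^{-j}s_j\,W,\qquad j\geq0 .
\end{equation}

\smallskip
\noindent{\it Step 1: Covering the contacts between marked clusters.} Let $\sA$ be the $\sigma$-field generated by $\gamma$ and by the numbers of points of $\eta_1$ on the edges. It determines the clusters of $\eta_1$ and their marks. Given $\sA$, the times of the points of $\eta_1$ are independent and uniform on $(0,1]$. We claim that
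\begin{equation}\label{e:cover}
\sum_{j\geq0}\PP(e\in E_j\,|\,\sA)\geq\frac14\qquad\mbox{for every }e\in\cE_h(1).
\end{equation}

Fix such an edge, and let $\psi(s)$ be the conditional probability, given $\sA$, that $e$ is spanned by $\eta_{1-s}$. Equivalently, $\psi(s)$ is the probability that $e$ remains spanned when each point of $\eta_1$ is deleted independently with probability $s$. The function $\psi$ is continuous and nonincreasing. Also $\psi(0)=1$, since both ends of $e$ lie in marked clusters of $\eta_1$.

Suppose first that $\psi(s_0)\geq1/2$. The ends of $e$ lie in distinct clusters at all times up to $1$. If $e$ is spanned by $\eta_{1-s_0}$, both clusters must therefore be marked at that time, which means that $e\in E_0$. This proves (\ref{e:cover}) in the first case.

Otherwise there exists an $\sA$-measurable index $j\geq1$ such that $s=s_j$ satisfies
\[
\psi(s)\geq1/2>\psi(2s).
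\]
We use the splitting argument of Bollob\'as and Thomason \cite{BT}. Perform three independent deletions of $\eta_1$, each with probability $2s$. Their union removes each point with probability at most $6s$. If $e$ is still spanned after the union, it is still spanned after each deletion taken separately. Hence $\psi(6s)\leq\psi(2s)^3\leq1/8$.

Let $\eta'$ and $\eta''$ be obtained from $\eta_1$ by removing the points with times in $(1-7s,1-s]$ and in $(1-13s,1-7s]$, respectively. With conditional probability at least $\frac12-\frac18-\frac18=\frac14$, the edge $e$ is spanned by $\eta_{1-s}$, but neither by $\eta'$ nor by $\eta''$. Now $\eta_{1-13s}$ is contained in $\eta'$, and every configuration $\eta_{1-13s}\cup\{z\}$ with $z\in\eta_{1-s}$ is contained in $\eta'$ or in $\eta''$. Thus $e\in E_j$ on this event, and (\ref{e:cover}) is proved.

\smallskip
\noindent{\it Step 2: Pairs of marked clusters.} Let $\sP^*\subset\sP_1$ be the set of pairs in which both clusters are marked. Every edge between two such clusters belongs to $\cE_h(1)$, so that (\ref{e:cover}) gives
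\[
\tau(A,B)\leq4\sum_{j\geq0}\EE[\tau^{E_j}(A,B)\,|\,\sA],\qquad\{A,B\}\in\sP^* .
\]
The set $\sP^*$ is $\sA$-measurable. We apply successively Minkowski's inequality, the conditional Jensen inequality, Lemma \ref{l:restrict} and (\ref{e:sparse}):
\begin{eqnarray*}
\Big(\EE\sum_{\{A,B\}\in\sP^*}\tau(A,B)^q\Big)^{1/q}
&\leq&4\sum_{j\geq0}\Big(\EE\sum_{\{A,B\}\in\sP_1}\tau^{E_j}(A,B)^q\Big)^{1/q}\\
&\leq&4\sum_{j\geq0}\Big(c_q(n)\,s_j^{1-q}\,\EE\,w(E_j)\Big)^{1/q}\\
&\leq&4\Big(C\theta s_0^{2-q}c_q(n)W\Big)^{1/q}\sum_{j\geq0}2^{-j(3-q)/q}.
\end{eqnarray*}
Since $(3-q)/q\geq1/5$ and $s_0\geq\theta\sqrt{h_0}$, there is an absolute constant $C_1$ such that
\begin{equation}\label{e:marked}
\EE\sum_{\{A,B\}\in\sP^*}\tau(A,B)^q\leq C_1\theta\,\big(\theta\sqrt{h_0}\big)^{2-q}\,c_q(n)\,W .
\end{equation}

\smallskip
\noindent{\it Step 3: Closing the inequality.} Fix $\theta$ so that $C_1\theta\leq1/4$. This determines $h_0=h_0(\theta^2)$. Then fix $q>2$ so close to $2$ that $(\theta\sqrt{h_0})^{2-q}\leq2$. These choices depend neither on $G$ nor on $n$, and the right-hand side of (\ref{e:marked}) is now at most $\frac12c_q(n)W$.

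If $A$ is an unmarked cluster, then $\sum_{B\ {\rm marked}}\tau(A,B)^q\leq\tau(A,\cG_h)^q$. By Lemma \ref{l:third}, the pairs outside $\sP^*$ therefore contribute to $S_q(G)$ at most
\[
\EE\sum_{\{A,B\}\in\sP_1^h}\big(\tau(A,B)+\tau(A,B)^3\big)\leq Ch_0^{-1/2}W .
\]
Taking the supremum over $G$ gives
\[
c_q(n)\leq\tfrac12c_q(n)+Ch_0^{-1/2}.
\]
As $c_q(n)$ is finite, it is bounded by an absolute constant. This proves that $S_q(G)\leq CW$.

Finally, apply Lemma \ref{l:restrict} with $s=1/2$, taking for $E'$ the set of edges that join distinct clusters of $\eta_{1/2}$. Then $\tau^{E'}=\tau$ on $\sP_1$, and $\EE\,w(E')\leq2|V|$ by (\ref{e:Ymean}). Hence $S_q(G)\leq C|V|$.\fin

\section{Applications to lattice percolation}\label{s:lattice}

Let $q$ be the exponent in Theorem \ref{t:contact}, and set
\[
\eps_0:=\frac12-\frac1q>0,\qquad\eps:=\frac{\eps_0}{1+\eps_0}<\eps_0.
\]
Applying the theorem to the weights $tw$, we obtain for every $t>0$
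\begin{equation}\label{e:scaled}
\EE\sum_{\{A,B\}\in\sP_t}\tau(A,B)^q\leq Ct^{-q}\min\{tW,|V|\}.
\end{equation}
The next statement contains the finite volume versions of Points (i)--(iii) of Theorem \ref{t:lattice}. We keep the notation of Section \ref{ss:ghost}.

\begin{prop}\label{p:finite}
Every network without isolated vertices has the following properties.
\begin{itemize}
\item[\rm (a)] For $h>0$ and $t\geq1/2$, one has $\pi_h(t)\leq Ch^{1/2+\eps_0}W$.
\item[\rm (b)] For $t,t'\in I$, one has $0\leq k''(t)\leq CW$ and $|k''(t)-k''(t')|\leq CW|t-t'|^{\eps}$.
\item[\rm (c)] For $x,y\in V$ and $t>0$, one has $t\,\frac{d}{dt}\PP(y\in\cC_x)\leq C|V|^{1/2-\eps_0}$.
\end{itemize}
\end{prop}

\noindent{\it Proof.} (a) A new point on $e$ can decrease $w(\cE_h(t))$ only if $e\in\cE_h(t)$, and the decrease is then $\tau_e$. By (\ref{e:russo}), H\"older's inequality and (\ref{e:scaled}), we have for $t\geq1/2$
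\[
\pi_h'(t)\geq-\EE\sum_{e\in\cE_h(t)}w_e\tau_e\geq-C\,\pi_h(t)^{\frac{q-2}{q-1}}\,W^{\frac1{q-1}}.
\]
The positive function $\chi=(\pi_h/W)^{1/(q-1)}$ therefore satisfies $\chi'\geq-C_2$ on $[1/2,\infty)$, for an absolute constant $C_2$. Moreover, $b_h(t)\leq\sum_x\PP(\gamma_x\leq h)\leq2hW$. By (\ref{e:pi}),
\[
2h\geq\frac1W\int_t^\infty\pi_h(u)\,du\geq\int_0^{\chi(t)/C_2}\big(\chi(t)-C_2s\big)^{q-1}ds=\frac{\chi(t)^q}{qC_2}.
\]
Thus $\pi_h(t)\leq Ch^{1-1/q}W$, which is the claim.

\smallskip
(b) The first bound follows from (\ref{e:kder}), (\ref{e:scaled}) and $\tau^2\leq\tau+\tau^q$. For the second one, let $h_j=2^{-j}$ and
\[
g_j:=a_{h_{j+1}}'-a_{h_j}'=\pi_{h_{j+1}}-\pi_{h_j},\qquad j\geq0.
\]
Let $\|\cdot\|$ be the supremum norm on $I$. Point (a) and Lemma \ref{l:third} give
\[
\|g_j\|\leq CWh_j^{1/2+\eps_0},\qquad\|g_j''\|\leq CWh_j^{-1/2}.
\]
By Taylor's formula, $\|g_j'\|\leq2\|g_j\|/s+s\|g_j''\|/2$ for $0<s\leq1/2$. The choice $s=\frac12h_j^{(1+\eps_0)/2}$ yields $\|g_j'\|\leq CWh_j^{\eps_0/2}$.

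Since $k'=a_h'-\pi_h$ and $\|\pi_h\|\to0$ as $h\to0$, we have $k'=a_1'+\sum_jg_j$, and this series can be differentiated term by term. Using also $\|a_1'''\|\leq CW$, we get
\[
|k''(t)-k''(t')|\leq CW|t-t'|+CW\sum_{j\geq0}\min\big\{h_j^{\eps_0/2},\,h_j^{-1/2}|t-t'|\big\}\leq CW|t-t'|^{\eps}.
\]

\smallskip
(c) By (\ref{e:russo}), the derivative equals $\EE[\tau(\cC_x,\cC_y);\,\cC_x\neq\cC_y]$. By Jensen's inequality and (\ref{e:scaled}), this is at most $Ct^{-1}|V|^{1/q}$.\fin

\noindent{\it Proof of Theorem \ref{t:lattice}.} Fix $p\in(0,1)$. Let $G$ be the box $\Lambda_\ell$, with every edge given the weight $w_0=-\log(1-p)$. Then $\eta_t$ is percolation with parameter $1-e^{-tw_0}$, and $W\leq dw_0|\Lambda_\ell|$.

\smallskip
(i) As $\ell\to\infty$, the functions $k(t)/|\Lambda_\ell|$ converge pointwise to $\kappa(1-e^{-tw_0})$; see \cite[Section 4.1]{Gri}. By (\ref{e:Ymean}) and Proposition \ref{p:finite}(b), these functions and their first two derivatives are bounded on $I$ uniformly in $\ell$, and the second derivatives are uniformly $\eps$-H\"older. By the Arzel\`a-Ascoli theorem, the limit has an $\eps$-H\"older second derivative on $I$. Hence so does $\kappa$ on a neighbourhood of $p$, and $p$ is arbitrary.

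\smallskip
(ii) By symmetry, the probability $\varrho_n$ to be estimated is the same for all edges. If $e$ is at distance more than $n$ from the complement of $\Lambda_\ell$, the event in $\ZZ^d$ implies the corresponding event in $\Lambda_\ell$. Take $h=1/n$. Given $\eta$, two distinct clusters with at least $n$ vertices are both marked with probability at least $(1-e^{-w_0})^2=p^2$. Therefore
\[
\liminf_{\ell\to\infty}\frac{\pi_h(1)}{W}\geq p^2\varrho_n,
\]
and Proposition \ref{p:finite}(a) gives the result.

\smallskip
(iii) We may assume that $A$ and $B$ are nonempty and disjoint. Identify each of them to a single vertex, discard the loops, and apply Proposition \ref{p:finite}(c) at $t=1$. The derivative in $t$ is $(1-p)w_0$ times the derivative in the percolation parameter, and $w_0\geq p$.

\smallskip
(iv) We have $\EE\xi_e\geq(1-p)^{2d}$, since $\xi_e=1$ when all the edges at one end of $e$ are closed. Formula (\ref{e:clark}), Jensen's inequality and (\ref{e:Ymean}) give
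\[
(1-p)^{4d}\,W\leq\sigma^2\leq\EE Y\leq|\Lambda_\ell| .
\]
As $W\geq w_0|\Lambda_\ell|/2$, the variance $\sigma^2$ is of order $|\Lambda_\ell|$, locally uniformly in $p$. The total variation bound now follows from Theorem \ref{t:tv}, with $K=|\Lambda_\ell|-F$ and $b=|\Lambda_\ell|-a$.

The Gaussian bound follows from it by the Berry-Esseen theorem for $\Po(\lambda)$, because $\EE K=b-\lambda$ and $|\lambda-\sigma^2|\leq1$. Finally, by Chebyshev's inequality, the integer-valued variable $K$ has an atom of mass at least $3/(16\sigma+4)$. Its Kolmogorov distance from any continuous law is at least half of this mass, which proves optimality.\fin

\begin{rem}{\rm
The proof of Point (i) uses only the convergence of $k(t)/|V|$ and a bound on $W/|V|$. It therefore applies, with the same exponent $\eps$, to every local weak limit of finite graphs with bounded degrees, and in particular to every amenable transitive graph.}
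\end{rem}

\section{Appendix: formulae of Malliavin calculus}

We work with the Poisson measure $\eta_1$, whose control has finite mass. Let $H$ and $H'$ be bounded functions of the numbers of points on the edges. They belong to the domain of the Malliavin derivative, whose value at $(e,t)$ is the add-one cost $D_e$. We write $\langle u,u'\rangle=\sum_ew_eu_eu'_e$. We denote by $L^{-1}$ the pseudo-inverse of the Ornstein-Uhlenbeck generator, which annihilates constants and multiplies the $j$th chaos by $-1/j$.

\medskip
\noindent\underline{\bf Integration by parts} (see \cite[Section 3 and Appendix]{Pec}). One has
\begin{equation}\label{e:ibp}
{\rm Cov}(H,H')=\EE\langle DH',-DL^{-1}H\rangle .
\end{equation}

\noindent\underline{\bf Mehler's formula} (see \cite[Section 3]{LPS}). For $s\in[0,1]$, keep each point of $\eta_1$ independently with probability $s$, and add an independent Poisson measure whose control is $1-s$ times that of $\eta_1$. Let $P_sH$ be the conditional expectation, given $\eta_1$, of $H$ evaluated at the new configuration. The operator $P_s$ is a contraction of $L^2$, and it preserves means, bounds and monotonicity. One has
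\begin{equation}\label{e:mehler}
-D_eL^{-1}H=\int_0^1P_sD_eH\,ds .
\end{equation}

\noindent\underline{\bf The martingale variance formula} (see \cite[Theorem 1.5]{LP}). One has
\begin{equation}\label{e:clark}
\Var H=\int_0^1\sum_{e\in E}w_e\,\EE\Big[\big(\EE[D_eH\,|\,\sF_t]\big)^2\Big]\,dt .
\end{equation}

\end{document}
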